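\documentclass[oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

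\begin{document}

\title{Geodesic distance for right-invariant metrics on diffeomorphism groups:
mixing at the critical exponent $W^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a path of diffeomorphisms with bounded volume distortion which mixes the torus to scale $\ve$ has $W^{1,1}$-length at least $c|\log\ve|^{1/9}$, in every dimension.
Thus Bressan's mixing conjecture, which is now known to fail as stated, holds up to a power.
The previous lower bound was the inverse of a tower of exponentials, and applied only to incompressible flows.
The same estimate shows that the $W^{1,1}$ geodesic distance on the volume-preserving diffeomorphisms of any closed manifold controls a logarithmic modulus of continuity in the mean.
It also gives a stability estimate for flows of $BV$ vector fields that depends only on their norm, and a quantitative form of Bressan's compactness conjecture.
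\end{abstract}

\section{Introduction, preliminaries and main result}

A right-invariant metric on a diffeomorphism group assigns a cost to every rearrangement of a manifold, and one would like to know what this cost detects.
For the Sobolev norms $W^{s,p}$ in dimension $n$, the first form of this question was settled by Jerrard and Maor \cite{JM19}, following \cite{MM05,BHP18,JM18}: the geodesic distance vanishes identically when $s<1$ and $sp\le n$, and is positive in all other cases.
On the borderline $s=1$, positivity comes from change of volume.

When the change of volume is kept bounded, the question is whether the distance detects the creation of small scales.
The threshold is again $s=1$.
For $s<1$, incompressible flows reach arbitrarily fine scales at bounded cost \cite{ACM19}.
For $s=1$ and $p>1$, mixing to scale $\ve$ costs at least $c|\log\ve|$, by a theorem of Crippa and De Lellis \cite{CDL08}.
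Bressan \cite{Bre03a} conjectured the same bound in the critical case $s=p=1$.
It holds if $L^1$ is replaced by the Hardy space \cite{HSSS18}, and for shear flows \cite{Coo23}.
Recently, however, Bou-Rabee and Cooperman \cite{BC26} constructed flows that mix superexponentially, so the conjecture fails in general.

Much less was known about lower bounds in the critical case.
The compactness theorems of Ambrosio \cite{Amb04}, for incompressible flows, and of Bianchini and Bonicatto \cite{BB20}, for nearly incompressible ones, imply that the cost tends to infinity as $\ve\to0$, but give no rate.
Huysmans and Said \cite{HS25} obtained the first explicit rate in the incompressible case; it bounds $1/\ve$ by a tower of exponentials.
In this paper we prove that the cost is at least a power of $|\log\ve|$, for all nearly incompressible flows.

\paragraph{Setting}
Let $n\ge2$ and $\T^n=\R^n/\mathbb Z^n$.
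Functions on $\T^n$ are identified with periodic functions, and flows are lifted to $\R^n$.
Matrices carry the Frobenius product $M:N$ and norm $|M|$, and $\|M\|$ is the operator norm.
Superscripts denote the coordinates of a vector and the rows of a matrix, so that $(\nabla u)^i=\nabla u^i$.

A smooth path of diffeomorphisms $(\vp_t)_{t\in[0,1]}$ of $\T^n$ with $\vp_0=\id$ is the flow of the vector field $u=\partial_t\vp_t\circ\vp_t^{-1}$.
Its homogeneous $W^{1,1}$-length is
\[
\LL=\int_0^1\!\!\int_{\T^n}|\nabla u|\,dx\,dt .
\]
We call the path \textbf{$\Lambda$-incompressible} if $\Lambda^{-1}\le\det\nabla\vp_t\le\Lambda$ for all $t$.
Let $\Omega=[0,1)^n$, with Lebesgue measure $\PP$ and expectation $\E$, and write $X_t(\omega)=\vp_t(\omega)$.
We will compare $X$ with a second family of trajectories.

\begin{definition}\label{def:approx}
An \textbf{$\ve$-approximate flow} of $u$ is a measurable family of maps $Y_t:\Omega\to\R^n$, absolutely continuous in $t$, such that the law of each $Y_t$ on $\T^n$ has density at most $\Lambda$, and
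\[
\E|Y_0-X_0|+\int_0^1\E\,|\dot Y_t-u(t,Y_t)|\,dt\le\ve .
\]
\end{definition}

For a closed Riemannian manifold $\M$, let $\Diff_\mu(\M)$ be the identity component of its group of volume-preserving diffeomorphisms.
We denote by $\dist^\mu_{1,1}(\id,\vp)$ the infimum of $\int_0^1(\|u\|_{L^1}+\|\nabla u\|_{L^1})\,dt$ over all paths from $\id$ to $\vp$ in this group.

\paragraph{Main results}
Everything in this paper follows from one estimate.

\begin{theorem}\label{thm:main}
Let $(\vp_t)$ be a $\Lambda$-incompressible path of length $\LL$, and let $Y$ be an $\ve$-approximate flow of its velocity field, with $0<\ve\le1/2$.
Then for every $t\in[0,1]$,
\[
\E\min\{|X_t-Y_t|,1\}\le C(n,\Lambda)\,\frac{1+\LL}{|\log\ve|^{1/9}} .
\]
\end{theorem}

The choice $Y_t(\omega)=\vp_t(\omega+z)$ gives
\begin{equation}\label{eq:transl}
\int_{\T^n}\min\{|\vp_t(x+z)-\vp_t(x)|,1\}\,dx\le C(n,\Lambda)\,\frac{1+\LL}{\big|\log|z|\big|^{1/9}},
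\qquad 0<|z|\le\tfrac12 .
\end{equation}
Following \cite{Bre03a}, let $S=\{0\le x^1<1/2\}\subset\T^n$, and say that $\vp$ \textbf{mixes to scale $\ve$} if $\vp(S)$ occupies between one third and two thirds of every ball of radius $\ve$.

\begin{theorem}\label{thm:mix}
There are $c,\ve_0>0$, depending only on $n$ and $\Lambda$, such that every $\Lambda$-incompressible path whose endpoint mixes to scale $\ve\le\ve_0$ has length
\[
\LL\ge c\,|\log\ve|^{1/9}.
\]
\end{theorem}

Self-similar schemes mix at cost $O(|\log\ve|)$ \cite{Bre03a,ACM19}, so the minimal cost lies between two powers of $|\log\ve|$.
By \cite{BC26}, the exponent $1/9$ cannot be replaced by $1$.
We have not optimized it, and the best exponent remains unknown.

For volume-preserving diffeomorphisms the estimate holds on every closed manifold.

\begin{theorem}\label{thm:manifold}
Let $\M$ be a closed connected $n$-dimensional Riemannian manifold with distance $d$.
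For all $\vp\in\Diff_\mu(\M)$ and $0<r\le1/2$,
\[
\frac1{r^n}\iint_{d(x,y)<r}d(\vp(x),\vp(y))\,dx\,dy\le C(\M)\,\frac{1+\dist^\mu_{1,1}(\id,\vp)}{|\log r|^{1/9}} .
\]
\end{theorem}

Some restriction on volume is needed here, since the identity component of the full diffeomorphism group of a sphere has finite $W^{1,1}$-diameter \cite{BM21}.

Theorem~\ref{thm:main} also has consequences for rough vector fields.
By a measure-preserving flow of a field in $L^1$ we mean a family of measure-preserving maps, starting from the identity, almost all of whose trajectories are absolutely continuous integral curves.

\begin{corollary}\label{cor:BV}
\begin{enumerate}
\item Let $u\in L^1((0,1);BV(\T^n;\R^n))$ be divergence free, and let $v$ be a vector field with $\|u-v\|_{L^1((0,1)\times\T^n)}\le\ve\le1/4$.
If $X$ and $Y$ are measure-preserving flows of $u$ and $v$, then
\[
\sup_t\E\min\{|X_t-Y_t|,1\}\le \frac{C(n)}{|\log\ve|^{1/9}}\Big(1+\int_0^1|Du_t|(\T^n)\,dt\Big).
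\]
\item A family of $\Lambda$-incompressible paths with bounded lengths and uniformly bounded velocity fields is precompact in $L^1([0,1]\times\Omega)$.
\end{enumerate}
\end{corollary}

The first part is a quantitative form of the stability theorem of \cite{Amb04}.
Unlike the estimates of \cite{Ngu21}, it depends on $u$ only through its norm.
The second part is the periodic case of Bressan's compactness conjecture \cite{Bre03b}, first proved in \cite{BB20}.
The proof here is independent of \cite{BB20}, and \eqref{eq:transl} appears to be the first explicit modulus of compactness in that setting.

The main difficulty, compared with the case $p>1$, is that a concentrated gradient can act on nearby particles at many scales at once.
The known remedy, due to Bouchut \cite{Bou01} and Ambrosio \cite{Amb04} and used for trajectories by Nguyen \cite{Ngu21}, is to measure closeness in a way adapted to the direction of $\nabla u$.
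But this direction varies in space and time, and $\LL$ gives it no modulus of continuity.

We keep track of the direction with a partition of unity, which is refined by an energy increment argument in the style of Frieze and Kannan \cite{FK99}.
The new point is to measure the complexity of the partition by how fast it changes \emph{along trajectories}.
This quantity is insensitive to the spatial scale, and it only grows additively under refinement.
That is why the final bound is polynomial.

Three other ingredients have earlier sources.
The logarithm of the distance between two trajectories is the functional of \cite{CDL08}.
The distinction between rank one and higher rank is that of Alberti's theorem \cite{Alb93}, although an elementary identity will suffice.
Finally, we measure distance across a layer by the mass in between.
This is the classical Lagrangian mass coordinate, and it is close in spirit to the cylinders of approximate flow in \cite{BB20}.

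\section{Averages over pairs of particles}\label{sec:pairs}

In Sections \ref{sec:pairs}--\ref{sec:proof} we fix $u$, $X$ and $Y$ as in Theorem~\ref{thm:main}, and put
\[
h=Y-X,\qquad w=\dot Y-u(t,Y),\qquad D_t=\partial_t+u\cdot\nabla .
\]
Constants $C$ depend only on $n$ and $\Lambda$.
We fix an integer $J\ge J_0(n,\Lambda)$, large enough that $e^J$ dominates the constants and the powers of $J$ that occur.
A function on $[0,1]\times\T^n$ is \emph{regular} if it lies in $W^{1,1}((0,1);C^j(\T^n))$ for every $j$.
Integrals without a specified domain are over $\T^n$, at a fixed time.

Let $0<R\le e^{-J}$.
A \textbf{weight at scale $R$} is a smooth function $\chi:\T^n\to(0,\infty)$ with
\[
|\nabla\chi|\le e^{-J}R^{-1}\chi .
\]
Such a weight is almost constant at scale $R$:
\begin{equation}\label{eq:slow}
|\chi(x)-\chi(y)|\le Ce^{-J}\chi(y)\qquad\text{if }|x-y|\le CR .
\end{equation}

In this section we write averaged velocity differences as integrals of $\nabla u$ against a test field, and show that the test field is almost transported by the flow.

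\begin{definition}\label{def:system}
A \textbf{system of pairs} at scale $R$ consists of a $\sigma$-finite measure space $(\Xi,\Q)$, absolutely continuous paths $X_t,V^-_t,V^+_t:\Xi\to\R^n$, jointly measurable sets $\Xi_t\subset\Xi$, a symmetric matrix $A$ with eigenvalues in $[J^{-2}R,CR]$, and a number $r_1\in[e^{-J},1]$, such that:
\begin{enumerate}
\item $|A^{-1}(V^+-V^-)|\le1$ and $|X-V^-|\le CR$ on $\Xi_t$;
\item the images of $\Q|_{\Xi_t}$ under $V_t^-$ and $V^+_t$ have densities at most $C$ on $\T^n$.
\end{enumerate}
For such a system and a weight $\chi$ we write
\[
\lambda=\max\{|A^{-1}(V^+-V^-)|,r_1\},\quad
\ell=1+\log\frac1{r_1},\quad
q=\|A\|\,\|A^{-1}\|,\quad
\av{g}=\int_{\Xi_t}\chi(X_t)\,g\,d\Q .
\]
\end{definition}

\begin{lemma}\label{lem:difference}
For every smooth function $f$ on $\T^n$,
\[
\av{\frac{|f(V^+)-f(V^-)|}{\lambda}}\le C\ell\int\chi\,|A\nabla f| .
\]
\end{lemma}

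\begin{proof}
Here and in the next lemma we may assume that $A=I$.
Indeed, substitute $x=A\tilde x$ and divide $\Q$ by $\det A$.
The torus becomes a flat torus in which balls of radius $10$ are embedded, and the density bounds are preserved.
The vector $A\nabla f$ becomes the gradient of $f$.
The velocity field becomes $A^{-1}u(t,A\tilde x)$, whose gradient is bounded by $q|\nabla u|$.
By \eqref{eq:slow}, the values of $\chi$ at $X$ and on $B(V^-,3)$ agree up to a factor $1+O(e^{-J})$.

For $r\le1$ let
\[
O_rf(x)=r^{-n-1}\int_{B(x,2r)}|f(x)-f(z)|\,dz .
\]
Integrating $\nabla f$ along segments gives $\int\chi\,O_rf\le C\int\chi|\nabla f|$.
Hence, by the density bounds,
\begin{equation}\label{eq:O}
\av{O_rf(V^-)+O_rf(V^+)}\le C\int\chi|\nabla f| .
\end{equation}
If $|V^+-V^-|\le r$, then averaging the triangle inequality over $z\in B(V^-,r)$ gives
\[
|f(V^+)-f(V^-)|\le Cr\big(O_rf(V^-)+O_rf(V^+)\big).
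\]
Use this with the smallest $r=e^{-j}$, $j\in\mathbb Z$, such that $r\ge\lambda$.
Since $0\le j\le\log(1/r_1)$, summing \eqref{eq:O} over these $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:test}
Let $a_t:\Xi\to\R$ be absolutely continuous in $t$, with $|a|\le C/\lambda$ on $\Xi_t$ and $a=0$ outside $\Xi_t$.
Assume that $\int_0^1\int_{\Xi_t}(|\dot a|+|\dot V^-|+|\dot V^+|)\,d\Q\,dt<\infty$.
Then there are regular vector fields $T,T^0$ such that the following hold for almost every $t$ and every weight $\chi$ at scale $R$.
\begin{enumerate}
\item $|T|\le C\ell$, $|T^0|\le C$, and $|\nabla T|+|\nabla T^0|\le Ce^{2J}\|A^{-1}\|$.
\item For smooth $f$ and $G=\nabla f$,
\[
\Big|\av{a\big(f(V^+)-f(V^-)\big)}-\int\chi\,(T\cdot AG+T^0\cdot A\nabla f)\Big|
\le C\ell e^{-J}\int\chi\,(|AG|+|A\nabla f|).
\]
If $A$ is a multiple of $I$, this holds for every smooth field $G$ with $\dv G=\Delta f$.
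\item With $w^\pm=\dot V^\pm-u(t,V^\pm)$,
\[
\int\chi\,(|D_tT|+|D_tT^0|)\le C\ell\av{\lambda|\dot a|}+C\ell^2q\int\chi|\nabla u|
+C\ell e^{2J}\|A^{-1}\|\av{|w^-|+|w^+|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $A=I$, and let $r_0=e^{-2J}$.
Fix a radial $\phi\in C_c^\infty(B_1)$ of integral one, and let $\psi\in C_c^\infty(B_1)$ satisfy $\nabla\psi(z)=-z\phi(z)$.
With the usual scaling $\phi_r=r^{-n}\phi(\cdot/r)$, we have $\partial_r\phi_r=r\Delta\psi_r$.
Therefore, whenever $\dv G=\Delta f$,
\begin{equation}\label{eq:LP}
f=(f-\phi_{r_0}*f)+\phi*f-\int_{r_0}^1 r\sum_j\partial_j\psi_r*G^j\,dr .
\end{equation}
Define the kernels
\begin{align*}
k_r(z)&=r^2a\,\big[\nabla\psi_r(V^--z)-\nabla\psi_r(V^+-z)\big],\\
k^0(z)&=a\,(V^+-V^-)\int_0^1\phi\big(V^-+s(V^+-V^-)-z\big)\,ds,
\end{align*}
regarded as functions on the torus.
Set
\[
T=\int_{r_0}^1\!\int k_r\,d\Q\,\frac{dr}r,\qquad T^0=\int k^0\,d\Q .
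\]
These fields are regular, by the integrability assumption.

Let $\one^\pm$ be the indicator function of $\{|z-V^\pm|\le2r\}$, and put $b_r=r^{-n}(\one^-+\one^+)$ and $\gamma_r=\min\{1,r/r_1\}$.
Then
\[
\int_{\Xi_t}b_r(z)\,d\Q\le C\quad\text{for all }z,\qquad \int_{r_0}^1\gamma_r\,\frac{dr}r\le\ell .
\]
We claim that, on $\Xi_t$,
\begin{align}
|k_r|+r|\nabla k_r|&\le C\gamma_rb_r,\label{eq:k1}\\
|D_tk_r|&\le C\gamma_r\Big[\Big(\lambda|\dot a|+\frac{|\dot V^+-\dot V^-|}\lambda\Big)b_r
+r^{-n-1}\sum_\pm\one^\pm\,|\dot V^\pm-u(z)|\Big].\label{eq:k2}
\end{align}
For $r\le\lambda$, estimate the two terms of $k_r$ separately.
Here we use $r/\lambda\le\gamma_r$ and
\[
D_t\big[\nabla\psi_r(V^\pm-z)\big]=\nabla^2\psi_r(V^\pm-z)\,\big(\dot V^\pm-u(z)\big).
\]
For $r>\lambda$ we have $\gamma_r=1$.
In this range, apply the mean value theorem to the difference in $k_r$, using $|a|\,|V^+-V^-|\le C$.
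For \eqref{eq:k2}, first write the derivative of that difference as
\[
\big[\nabla^2\psi_r(V^--z)-\nabla^2\psi_r(V^+-z)\big]\big(\dot V^--u(z)\big)-\nabla^2\psi_r(V^+-z)\,(\dot V^+-\dot V^-).
\]
This proves the claim.
Direct differentiation shows that $k^0$ satisfies \eqref{eq:k1} and \eqref{eq:k2} with $r=1$.
Outside $\Xi_t$ the kernels vanish, and so do their time derivatives almost everywhere.

Part 1 follows from \eqref{eq:k1}.

For part 2, insert \eqref{eq:LP} into $a(f(V^+)-f(V^-))$.
The last two terms give $\int k^0\cdot\nabla f\,dz$ and $\int_{r_0}^1\int k_r\cdot G\,dz\,\frac{dr}r$.
By \eqref{eq:slow} and \eqref{eq:k1}, replacing $\chi(X)$ by $\chi(z)$ in their averages produces an admissible error.
The first term of \eqref{eq:LP} is bounded by $Cr_0O_{r_0}f$, and $r_0|a|\le Ce^{-J}$.
So its contribution is admissible by \eqref{eq:O}.

For part 3, \eqref{eq:k2} gives
\[
\int\chi|D_tk_r|\,dz\le C\gamma_r\,\chi(X)\Big[\lambda|\dot a|+\frac{|u(V^+)-u(V^-)|}{\lambda}
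+\sum_\pm\Big(O_ru(V^\pm)+\frac{|w^\pm|}{r_0}\Big)\Big],
\]
and likewise for $k^0$.
Integrate in $\Q$ and in $r$, and use Lemma~\ref{lem:difference} and \eqref{eq:O}.
\end{proof}

\section{Separation functions}\label{sec:separation}

Given a direction $P$ in the space of matrices, we now construct a function that records whether $X$ and $Y$ have separated to distance $R$.
It is designed so that the component of $\nabla u$ along $P$ has almost no effect on it.
We use the abbreviation
\[
\mathcal E(\chi)=e^{3J}R^{-1}\,\E\big[\chi(X)|w|\big].
\]

\begin{proposition}\label{prop:sep}
For every $n\times n$ matrix $P$ with $|P|=1$, and every $0<R\le e^{-J}$, there are a function $\Psi_t:\Omega\to[0,1]$, absolutely continuous in $t$ with $\dot\Psi\in L^1([0,1]\times\Omega)$, and a regular matrix field $H$, with the following properties.
\begin{enumerate}
\item $\Psi_t=0$ if $|h_t|\le e^{-J}R$, and $\Psi_t=1$ if $|h_t|\ge R$.
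\item $|H|\le CJ^2$, $\ |H:P|\le C/J$, and $|\nabla H|\le e^{3J}/R$.
\item For almost every $t$ and every weight $\chi$ at scale $R$,
\begin{align}
\E\big[\chi(X)\dot\Psi\big]&\le\int\chi\,H:\nabla u+\frac1J\int\chi|\nabla u|+\mathcal E(\chi),\label{eq:rate}\\
\int\chi|D_tH|&\le CJ^3\int\chi|\nabla u|+\mathcal E(\chi).\label{eq:defect}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of $P$.
Fix a smooth $F:\R\to[0,1]$ with $F=0$ on $(-\infty,0]$ and $F=1$ on $[1,\infty)$.
In the systems below, each $w^\pm$ is either $0$ or $w$.
The integrability assumption of Lemma~\ref{lem:test} will hold because $u$ is smooth and $w$ is integrable.

\medskip\noindent\textbf{Case 1: $\sigma_2\ge J^{-2}$.}
We first find a linear map $\G$ on matrices such that
\begin{equation}\label{eq:G}
\G P=0,\qquad |\G M|\le CJ^2|M|,\qquad \dv(\G\nabla v)^i=\Delta v^i\quad\text{for all smooth }v .
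\end{equation}
Choose orthonormal bases of the domain and of the target in which $P=\diag(\sigma_1,\dots,\sigma_n)$, and denote the first of them by $(\mathbf e_i)$.
Put $i^*=2$ if $i=1$, and $i^*=1$ otherwise.
Define
\[
(\G\nabla v)^i=\nabla v^i-\frac{\sigma_i}{\sigma_{i^*}}\big(\mathbf e_i\,\partial_{i^*}v^{i^*}-\mathbf e_{i^*}\,\partial_iv^{i^*}\big).
\]
The field in parentheses is divergence free, and it equals $\sigma_{i^*}\mathbf e_i$ when $\nabla v=P$.
This gives \eqref{eq:G}, which does not depend on the choice of bases.

Now let
\[
\Psi=F\Big(1+\frac1J\log\frac{|h|}R\Big).
\]
Part 1 is clear.
Consider the system with $(\Xi,\Q)=(\Omega,\PP)$, $(V^-,V^+)=(X,Y)$, $A=RI$, $r_1=e^{-J}$ and $\Xi_t=\{e^{-J}R\le|h_t|\le R\}$.
Here $\lambda=|h|/R$, $\ell=J+1$ and $q=1$.
We have
\[
\dot\Psi=\frac1{JR}\sum_ia^i\dot h^i,\qquad a=F'(\cdots)\,\frac{Rh}{|h|^2},
\]
with $|a|\le C/\lambda$ and $\lambda|\dot a|\le C|\dot h|/(R\lambda)$.
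Since $\dot h=u(Y)-u(X)+w$, Lemma~\ref{lem:difference} gives
\begin{equation}\label{eq:adot1}
\av{\lambda|\dot a|}\le CJ\int\chi|\nabla u|+Ce^JR^{-1}\E\big[\chi(X)|w|\big].
\end{equation}
Let $T_i,T_i^0$ be the fields given by Lemma~\ref{lem:test} for $a^i$, and define $H$ by
\[
H:M=\frac1J\sum_i\big(T_i\cdot(\G M)^i+T_i^0\cdot M^i\big).
\]
Part 1 of that lemma and \eqref{eq:G} give part 2 of the proposition.
In particular $|H:P|\le C/J$, because only the fields $T_i^0$ contribute to it.
Part 2 of the lemma, with $f=u^i$ and $G=(\G\nabla u)^i$, gives \eqref{eq:rate}.
Part 3 of the lemma and \eqref{eq:adot1} give \eqref{eq:defect}, the leading coefficient being $J^{-1}\cdot J^2\cdot J^2$.

\medskip\noindent\textbf{Case 2: $\sigma_2<J^{-2}$.}
Choose orthonormal coordinates $x=(x^1,x')$ such that
\begin{equation}\label{eq:rankone}
|P\mathbf e_j|\le J^{-2}\qquad\text{for }j\ge2 .
\end{equation}
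The model is a velocity field that depends only on $x^1$.
Its flow maps hyperplanes $\{x^1=\text{const}\}$ to such hyperplanes, and conserves the mass between any two of them.
We therefore use this mass in place of $h^1$.

Introduce a third particle $Z_t=\vp_t(\zeta)$, $\zeta\in\R^n$.
The image of $d\zeta$ under $Z_t$ has density between $\Lambda^{-1}$ and $\Lambda$.
Fix nonnegative smooth functions $\theta$ on $\R$ and $\eta$ on $\R^{n-1}$, of integral one and supported in the unit balls.
Let $\Theta$ be a primitive of $\theta$, let $s=R/J^2$, and define
\[
\beta=\Theta\Big(\frac{Z^1-X^1}s\Big)-\Theta\Big(\frac{Z^1-Y^1}s\Big),\qquad
m=R^{1-n}\int_{\R^n}\eta\Big(\frac{Z'-X'}R\Big)\,\beta\,d\zeta .
\]
As a function of $Z^1$, $\beta$ has constant sign and integral $h^1$.
Hence $\Lambda^{-1}|h^1|\le|m|\le\Lambda|h^1|$.
Put
\[
\xi=\frac1R\,(Jm,\,h')\in\R^n,\qquad \Psi=F(4|\xi|^2-1).
\]
If $|h|\le e^{-J}R$ then $|\xi|\le1/2$, and if $|h|\ge R$ then $|\xi|\ge1$.
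This proves part 1.

Let $c=8F'(4|\xi|^2-1)\,\xi$.
This is a smooth function of $\xi$ that vanishes outside $\Omega_t=\{|\xi|\le1\}$.
On $\Omega_t$ we have $|h^1|\le\Lambda R/J$ and $|h'|\le R$.
Write $\theta_X=\theta((Z^1-X^1)/s)$, similarly $\theta_Y$, and omit the argument of $\eta$.
Then
\begin{align}
\dot\Psi&=\frac JR\,c^1\dot m+\frac1R\,c'\cdot\dot h',\notag\\
\dot m&=R^{-n}\!\int\beta\,\nabla\eta\cdot(\dot Z'-\dot X')\,d\zeta
+J^2R^{-n}\!\int\eta\,\big[\theta_X(\dot Z^1-\dot X^1)-\theta_Y(\dot Z^1-\dot Y^1)\big]\,d\zeta .\label{eq:mdot}
\end{align}
Consequently $\E[\chi(X)\dot\Psi]$ is the sum of the $2n$ terms $\kappa\,\big\langle a\,(\dot V^+-\dot V^-)^i\big\rangle$ listed below:
\[
\begin{array}{c|c|c|c|c|c}
(V^-,V^+)&\Q&A&\kappa&a&i\\ \hline
(X,Y)&\PP&A_1&1/R&c^i&2,\dots,n\\
(X,Z)&JR^{-n}\,\PP\otimes d\zeta&A_1&1/R&c^1\beta\,\partial_i\eta&2,\dots,n\\
(X,Z)&J^2R^{-n}\,\PP\otimes d\zeta&A_2&J/R&c^1\eta\,\theta_X&1\\
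(Y,Z)&J^2R^{-n}\,\PP\otimes d\zeta&A_2&J/R&-c^1\eta\,\theta_Y&1
\end{array}
\]
Here
\[
A_j=(2\Lambda+4)R\,\diag(J^{-j},1,\dots,1),\qquad r_1=1,
\]
and $\Xi_t$ is the set where $\omega\in\Omega_t$ and $|A^{-1}(V^+-V^-)|\le1$.
In each row $|a|\le C$, and $a$ vanishes outside $\Xi_t$.

These are systems of pairs, with $\lambda=\ell=1$ and $q\le J^2$.
This is clear for the first row.
In the other rows $\Q\le C(\det A)^{-1}\,\PP\otimes d\zeta$.
Integrating out $\zeta$ shows that the projection of $\Q|_{\Xi_t}$ to $\Omega$ is at most $C\,\PP|_{\Omega_t}$, so its images under $X$ and $Y$ have bounded density.
Integrating out $\omega$, and using the density bound for $V^-$, shows the same for $Z$.

In each row, any two of the particles involved are within distance $CR$ of each other.
They therefore also form a system of pairs with $A=CRI$ and $r_1=1$.
By Lemma~\ref{lem:difference}, for any two such particles $U$ and $\tilde U$,
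\[
\big\langle|\dot U-\dot{\tilde U}|\big\rangle\le C\mathcal B,\qquad
\mathcal B:=R\int\chi|\nabla u|+\E\big[\chi(X)|w|\big].
\]
By \eqref{eq:mdot}, it follows that $\E[\chi(X)\one_{\Omega_t}|\dot m|]\le C\mathcal B$.
Each $a$ is a smooth function, with bounded derivatives, of $\xi$, $(Z'-X')/R$, $(Z^1-X^1)/s$ and $(Z^1-Y^1)/s$.
Therefore
\begin{equation}\label{eq:adot2}
\av{|\dot a|}\le\frac{C\mathcal B}s=CJ^2\int\chi|\nabla u|+CJ^2R^{-1}\E\big[\chi(X)|w|\big].
\end{equation}

Apply Lemma~\ref{lem:test} to each of the $2n$ terms, and define
\[
H:M=\sum_{\text{terms}}\kappa\,(T+T^0)\cdot AM^i .
\]
In every row $\kappa\|A\|\le CJ$.
This gives $|H|\le CJ$ and the bound on $\nabla H$.
By \eqref{eq:rankone},
\[
\frac1R\,|A_1P^i|\le C(J^{-1}+J^{-2}),\qquad \frac JR\,|A_2P^i|\le CJ\cdot J^{-2},
\]
so $|H:P|\le C/J$.
Part 2 of Lemma~\ref{lem:test}, with $f=u^i$ and $G=\nabla f$, gives \eqref{eq:rate}.
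Part 3 and \eqref{eq:adot2} give \eqref{eq:defect}, the leading coefficient being $J\cdot J^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By rescaling time, it suffices to treat $t=1$.
If $\LL=0$ then $\E|h_1|\le\ve$, so assume that $\LL>0$.
Let
\[
J=\big\lfloor(|\log\ve|/9)^{1/9}\big\rfloor .
\]
We may assume that $J\ge J_0$, since otherwise the theorem holds with a large constant.
Set
\[
K=J^8,\qquad \tau=J^{-2},\qquad R_k=e^{-5Jk}\quad(k\ge1).
\]
Since $\ve\le e^{-9J^9}$, we have
\begin{equation}\label{eq:small}
e^{3J}R_k^{-1}\ve\le1/J\qquad\text{for }1\le k\le K .
\end{equation}
In this section $\iint$ denotes integration over $[0,1]\times\T^n$.

\paragraph{General strategy of the proof:}
A pair that starts very close and ends at distance at least $R_1$ must cross each of the $K$ disjoint intervals $I_k=(e^{-J}R_k,R_k)$.
We bound the probability of crossing $I_k$, and show that the average of these bounds over $k$ is $O((1+\LL)/J)$.

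\paragraph{A sketch of the construction:}
For the interval $I_k$ we use a partition of unity on space-time.
On each of its pieces we take the separation function adapted to the mean direction $P$ of $\nabla u$ on that piece.
This leaves two errors.
\begin{enumerate}
\item The components of $\nabla u$ orthogonal to $P$ still act on the pair.
If their effect is significant, we use the test field $H$ to refine the partition.
This increases an energy which is bounded by $\LL$, so it cannot happen often.
\item Particles move between the pieces, and thereby switch separation functions.
A switch matters only for the one interval $I_k$ that contains the current value of $|h|$.
The total amount of switching is controlled by \eqref{eq:defect}.
\end{enumerate}

\paragraph{Step I: the partitions of unity}
For $1\le k\le K+1$ we construct a finite family $(\chi_\alpha)_{\alpha\in\mathcal A_k}$ of regular functions with $\sum_\alpha\chi_\alpha=1$, such that every $\chi_\alpha(t,\cdot)$ is a weight at scale $R_k$.
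The first family consists of the constant function $1$.

Suppose the $k$-th family is given, with $k\le K$.
For $\alpha\in\mathcal A_k$ put
\[
M_\alpha=\iint\chi_\alpha\nabla u,\qquad \mu_\alpha=\iint\chi_\alpha|\nabla u|>0 .
\]
Then $\sum_{\alpha\in\mathcal A_k}\mu_\alpha=\LL$.
Choose a unit matrix $P_\alpha$ with $M_\alpha=|M_\alpha|P_\alpha$.
Let $\Psi^\alpha$ and $H_\alpha$ be given by Proposition~\ref{prop:sep} for $P_\alpha$ and $R_k$.

Fix an orthonormal basis of the orthogonal complement of $P_\alpha$.
Let $E_\alpha$ be an element $E$ of this basis that maximizes $\big|\iint\chi_\alpha(H_\alpha:E)(E:\nabla u)\big|$.
Define
\[
g_\alpha=c_0J^{-2}\,H_\alpha:E_\alpha,\qquad
N_\alpha=\iint\chi_\alpha g_\alpha\nabla u,\qquad
\nu_\alpha=|N_\alpha:E_\alpha|,
\]
where $c_0=c_0(n,\Lambda)\in(0,1/2)$ is small enough that $|g_\alpha|\le1/2$.
Expand $H_\alpha:\nabla u$ in $P_\alpha$ and the chosen basis.
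Since $|H_\alpha:P_\alpha|\le C/J$, we obtain
\begin{equation}\label{eq:expand}
\iint\chi_\alpha\,H_\alpha:\nabla u\le\frac CJ\,\mu_\alpha+CJ^2\nu_\alpha .
\end{equation}

The next family is obtained by replacing each $\chi_\alpha$ with the three functions
\begin{equation}\label{eq:refine}
(1-\tau)\chi_\alpha,\qquad \frac\tau2(1+g_\alpha)\chi_\alpha,\qquad \frac\tau2(1-g_\alpha)\chi_\alpha .
\end{equation}
They are positive and regular, and their sum is $\chi_\alpha$.
Their logarithmic gradients are at most
\[
\frac{e^{-J}}{R_k}+2|\nabla g_\alpha|\le\frac{e^{4J}}{R_k}=\frac{e^{-J}}{R_{k+1}},
\]
so they are weights at scale $R_{k+1}$.

\paragraph{Step II: the energy increment}
Let $\mathcal V_k=\sum_{\alpha\in\mathcal A_k}|M_\alpha|$, where $M_\alpha$ is defined in the same way for $k=K+1$.
Then $0\le\mathcal V_k\le\LL$.
If $P$ and $E$ are orthonormal and $M\ne0$, then
\[
|M|-P:M\ge\frac{|M|^2-(P:M)^2}{2|M|}\ge\frac{(E:M)^2}{2|M|}.
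\]
We apply this to $M_\alpha\pm N_\alpha$, whose norms are at most $\frac32\mu_\alpha$.
Since $E_\alpha:M_\alpha=0$,
\[
|M_\alpha+N_\alpha|+|M_\alpha-N_\alpha|\ge2|M_\alpha|+\frac{2\nu_\alpha^2}{3\mu_\alpha}.
\]
By \eqref{eq:refine}, it follows that $\mathcal V_{k+1}-\mathcal V_k\ge\frac\tau3\sum_{\alpha\in\mathcal A_k}\nu_\alpha^2/\mu_\alpha$.
Summing over $k$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:energy}
\sum_{k=1}^K\sum_{\alpha\in\mathcal A_k}\nu_\alpha\le\Big(\frac{3\LL}\tau\Big)^{1/2}(K\LL)^{1/2}=\sqrt3\,J^5\LL .
\end{equation}

\paragraph{Step III: the amount of switching}
Let $B_k=\sum_{\alpha\in\mathcal A_k}|D_t\chi_\alpha|$, so that $B_1=0$.
The coefficients of $\chi_\alpha$ in \eqref{eq:refine} are positive and sum to one.
The product rule therefore gives
\[
B_{k+1}\le B_k+\tau\sum_{\alpha\in\mathcal A_k}\chi_\alpha|D_tg_\alpha| .
\]
Hence every $B_k$ is bounded pointwise by the single function
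\[
B=\tau\sum_{k=1}^K\sum_{\alpha\in\mathcal A_k}\chi_\alpha|D_tg_\alpha| .
\]
By \eqref{eq:defect} and \eqref{eq:small}, for each $k$ we have
\[
\sum_{\alpha\in\mathcal A_k}\iint\chi_\alpha|D_tg_\alpha|\le CJ\LL+1 .
\]
Thus
\begin{equation}\label{eq:budget}
\iint B\le C\tau K(J\LL+1)\le CK\,\frac{1+\LL}J .
\end{equation}

\paragraph{Step IV: conclusion of the proof}
For $1\le k\le K$ define
\[
\Phi_k(t)=\E\sum_{\alpha\in\mathcal A_k}\chi_\alpha(t,X_t)\,\Psi^\alpha_t .
\]
By part 1 of Proposition~\ref{prop:sep}, Markov's inequality and \eqref{eq:small},
\[
\Phi_k(1)\ge\PP(|h_1|\ge R_1),\qquad \Phi_k(0)\le e^JR_k^{-1}\ve\le1/J .
\]
The function $\Phi_k$ is absolutely continuous, with
\[
\Phi_k'=\E\sum_\alpha(D_t\chi_\alpha)(t,X_t)\,\Psi_t^\alpha+\sum_\alpha\E\big[\chi_\alpha(t,X_t)\,\dot\Psi_t^\alpha\big].
\]
If $|h_t|\notin I_k$, then the numbers $\Psi_t^\alpha$ are either all $0$ or all $1$.
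In that case the first sum vanishes, because $\sum_\alpha D_t\chi_\alpha=0$.
So the first term is at most $\E[B(t,X_t)\one_{|h_t|\in I_k}]$.
We estimate the second term by \eqref{eq:rate}, \eqref{eq:expand} and \eqref{eq:small}.
Integrating in time,
\[
\PP(|h_1|\ge R_1)\le\int_0^1\E\big[B(t,X_t)\one_{|h_t|\in I_k}\big]\,dt
+C\,\frac{1+\LL}J+CJ^2\sum_{\alpha\in\mathcal A_k}\nu_\alpha .
\]

Now sum over $k$.
The intervals $I_k$ are disjoint and $X_t$ has density at most $\Lambda$, so the first terms add up to at most $\Lambda\iint B$.
By \eqref{eq:energy} and \eqref{eq:budget},
\[
K\,\PP(|h_1|\ge R_1)\le CK\,\frac{1+\LL}J+CJ^7\LL\le CK\,\frac{1+\LL}J .
\]
Finally,
\[
\E\min\{|h_1|,1\}\le R_1+\PP(|h_1|\ge R_1)\le C\,\frac{1+\LL}J,
\]
and $J\ge c|\log\ve|^{1/9}$.
This proves Theorem~\ref{thm:main}.\qed

\section{Proofs of Theorems \ref{thm:mix} and \ref{thm:manifold} and of Corollary \ref{cor:BV}}

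\begin{proof}[Proof of Theorem~\ref{thm:mix}]
The reversed path $\vp_{1-t}\circ\vp_1^{-1}$ is $\Lambda^2$-incompressible and has the same length.
Thus \eqref{eq:transl} holds for $\vp_1^{-1}$.

Let $S'=\{1/8\le x^1\le3/8\}$.
The set $\vp_1(S')$ has measure at least $1/(4\Lambda)$.
For each $x$ in this set, at least one third of the vectors $z\in B_\ve$ satisfy $x+z\notin\vp_1(S)$.
For these $z$ we have $|\vp_1^{-1}(x+z)-\vp_1^{-1}(x)|\ge1/8$.
Averaging \eqref{eq:transl} over $z\in B_\ve$ gives
\[
\frac1{96\Lambda}\le C\,\frac{1+\LL}{|\log\ve|^{1/9}},
\]
which proves the theorem for small $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
The left-hand side is bounded, so we may assume that $r$ is small.
Embed $\M$ smoothly in a torus $\T^N$.
Identify a tubular neighborhood with the set $\{(x,\xi):|\xi|<3r_*\}$ in the normal bundle, and let $\pi$ be its projection to $\M$.
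Fix a metric connection on the normal bundle.

Let $u$ generate a path from $\id$ to $\vp$ in $\Diff_\mu(\M)$, and let $u^h$ be its horizontal lift.
Parallel transport is an isometry on the fibers.
So the flow of $u^h$ preserves both $|\xi|$ and the measure $dx\,d\xi$.
The same is true of $\tilde u=\gamma(|\xi|)u^h$, where $\gamma$ is a smooth cutoff equal to $1$ on $[0,r_*]$ and to $0$ beyond $2r_*$.
Extend $\tilde u$ by zero to $\T^N$.

On $\{|\xi|\le2r_*\}$, the measure $dx\,d\xi$ has a smooth positive density with respect to Lebesgue measure.
Hence the flow $\tilde\vp_t$ of $\tilde u$ is $\Lambda$-incompressible, with $\Lambda=\Lambda(\M)$.
Moreover,
\[
\|\nabla\tilde u\|_{L^1}\le C(\|u\|_{L^1}+\|\nabla u\|_{L^1}).
\]
The tube $\{|\xi|\le r_*\}$ is invariant, and on it $\pi\circ\tilde\vp_1=\vp\circ\pi$ and $\pi$ is Lipschitz.

If $d(x,y)<r$ and $|\xi|\le r_*/2$, then the points of this tube that lie over $y$ and within distance $Cr$ of $(x,\xi)$ have fiber measure at least $cr^{N-n}$.
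Therefore
\[
\frac1{r^n}\iint_{d(x,y)<r}d(\vp(x),\vp(y))\,dx\,dy
\le\frac C{r^N}\int_{|z|\le Cr}\int_{\T^N}\min\{|\tilde\vp_1(p+z)-\tilde\vp_1(p)|,1\}\,dp\,dz .
\]
Apply \eqref{eq:transl} on $\T^N$, and take the infimum over paths.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BV}]
For part 1, extend $u$ by zero in time and mollify it in space and time.
This gives smooth divergence-free fields $u_j\to u$ in $L^1$, whose flows have length at most $\int_0^1|Du_t|(\T^n)\,dt$.
Since $X$ and $Y$ preserve measure, both are $2\ve$-approximate flows of $u_j$ for large $j$.
Apply Theorem~\ref{thm:main} to each of them, with $\Lambda=1$, and use the triangle inequality.

For part 2, the bound on the velocity fields makes the maps $(t,x)\mapsto\vp_t(x)-x$ uniformly bounded and uniformly Lipschitz in $t$.
By \eqref{eq:transl}, they are also equicontinuous in $L^1$ under spatial translations.
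The Kolmogorov--Riesz theorem gives precompactness.
\end{proof}

\end{document}
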